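\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,mathtools,amssymb,enumitem,esint}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\sfS}{{\sf S}}
\newcommand{\sfT}{{\sf T}}
\newcommand{\sfM}{{\sf M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{{\rm Vol}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\cut}{{\rm cut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\d}{{\rm d}}
\renewcommand{\phi}{\varphi}

\title[Lipschitz stability under Ricci lower bounds]{Lipschitz stability of volume, spectrum and Sobolev constants under Ricci curvature lower bounds}
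\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider closed $n$-manifolds with Ricci curvature and volume bounded below and diameter bounded above. We prove that on this class the volume is Lipschitz continuous for the Gromov-Hausdorff distance. The same holds for $\lambda_k^{-1/2}$, where $\lambda_k$ is the $k$-th eigenvalue of the Laplacian, with a constant independent of $k$, and for the optimal subcritical Sobolev constants. This gives the optimal rate, in the non-collapsed case, in the convergence theorems of Colding and Cheeger-Colding. The critical Sobolev constant behaves differently: for $n\ge5$ it is H\"older continuous with every exponent below $2/3$ and, in general, with no exponent above $2/3$. The main tool is a $BV$ estimate for the gradients of distance functions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

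\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n>2$, put $2^*\coloneqq 2n/(n-2)$ and fix $\Lambda>0$. For $2<q\le 2^*$ let $\sfS_q(M)$ be the optimal constant in the Sobolev inequality
\begin{equation}\label{eq:sob}
\sfS_q(M)\|u\|_{L^q}^2\le \|\nabla u\|_{L^2}^2+\Lambda\|u\|_{L^2}^2,\qquad\forall u\in W^{1,2}(M).
\end{equation}
If $\Ric\ge n-1$ and $\Lambda=n(n-2)/4$, a theorem of Ilias \cite{Il} gives
\begin{equation}\label{eq:ilias}
\sfS_{2^*}(M)=\Lambda\,\vol(M)^{2/n}.
\end{equation}
Nobili and Violo \cite{NV24} proved that functions which are almost extremal in this case are close to spherical bubbles. Like many stability theorems under Ricci lower bounds, their result is obtained by passing to a Gromov-Hausdorff limit. Fathi and Violo \cite{FV} point out that this method cannot produce estimates, and they obtain estimates for the distribution of $u$ by rearrangement instead.

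The method rests on the continuity of geometric and analytic quantities for the Gromov-Hausdorff distance $\sfd_{GH}$. For $n\ge2$, let $\cM=\cM(n,D,V)$ be the class of closed connected $n$-manifolds with
\[
\Ric\ge-(n-1),\qquad {\rm diam}\le D,\qquad \vol\ge V>0 .
\]
The following quantities are continuous on the closure of $\cM$:
\begin{itemize}
\item the volume, as conjectured by Anderson and Cheeger and proved by Colding \cite{Co} and Cheeger-Colding \cite{CC1};
\item the eigenvalues $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ of the Laplacian, by the solution of Fukaya's conjecture \cite{Fu} in \cite{CC3};
\item the Sobolev constants, including the critical one \cite{Ho,NV22}.
\end{itemize}
See \cite{DPG,GMS} for extensions to ${\rm RCD}$ spaces. These theorems come with no modulus of continuity, which leaves the following question.

\begin{itemize}
\item[$(Q)$] If $M,N\in\cM$ and $\sfd_{GH}(M,N)<\eps$, by how much can their volumes, eigenvalues and Sobolev constants differ?
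\end{itemize}

All these quantities are defined through the metric tensor, while $\sfd_{GH}$ gives no information below the scale $\eps$. In fact $M$ and $N$ need not be homeomorphic, however small $\eps$ is. Our first result says that the dependence is nevertheless linear.

\begin{theorem}\label{thm:vol}
There is $C=C(n,D,V)$ such that
\[
|\vol(M)-\vol(N)|\le C\,\sfd_{GH}(M,N),\qquad\forall M,N\in\cM .
\]
More precisely, suppose that $M,N$ are isometrically embedded in a metric space $Z$ at Hausdorff distance less than $\eps$. Then for every bounded Lipschitz $\phi\colon Z\to\R$,
\begin{equation}\label{eq:vol}
\Big|\int_M\phi\,\d\vol-\int_N\phi\,\d\vol\Big|\le C\eps\big(\sup|\phi|+\Lip(\phi)\big).
\end{equation}
\end{theorem}

For the spectrum, a single constant works for all the eigenvalues.

\begin{theorem}\label{thm:spec}
There is $C=C(n,D,V)$ such that
\[
\sup_{k\ge1}\big|\lambda_k(M)^{-1/2}-\lambda_k(N)^{-1/2}\big|\le C\,\sfd_{GH}(M,N),\qquad\forall M,N\in\cM .
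\]
\end{theorem}

For the Sobolev constants the answer changes at the critical exponent, where extremal functions can concentrate.

\begin{theorem}\label{thm:sob}
Let $n\ge3$, and set $a\coloneqq\frac12$ if $n\ge5$ and $a\coloneqq1$ if $n=3,4$. There is $C=C(n,D,V,\Lambda)$ such that, whenever $M,N\in\cM$ and $\sfd_{GH}(M,N)<\eps\le\frac12$,
\begin{align}
|\sfS_q(M)-\sfS_q(N)|&\le C(2^*-q)^{-a}\,\eps,\qquad \forall q\in(2,2^*),\label{eq:sub}\\
|\sfS_{2^*}(M)-\sfS_{2^*}(N)|&\le C\begin{cases}\eps^{2/3}|\log\eps|^{1/3}&\text{if }n\ge5,\\ \eps^{1/2}|\log\eps|^{1/2}&\text{if }n=3,4.\end{cases}\label{eq:crit}
\end{align}
Moreover, for every $n\ge 3$ and $\Lambda>0$ there are $D,V$ for which the right-hand side of \eqref{eq:crit} cannot be replaced by $o(\eps^{2/3})$.
\end{theorem}

We add a few remarks on these statements and on earlier work.
\begin{enumerate}[label=\roman*)]
\item The rate in Theorems \ref{thm:vol} and \ref{thm:spec} is optimal, as one sees by dilating a fixed manifold. By the continuity results above, all the estimates extend to non-collapsed Ricci limit spaces in the closure of $\cM$.
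\item The earlier rates known to us under a Ricci lower bound alone concern manifolds close to a model space. The arguments of \cite{Co} give a power $\alpha(n)<1$ near a Euclidean ball, and Aubry \cite{Au} obtained H\"older estimates near the sphere. Bru\`e, Mondino and Semola \cite{BMS} bound the volume deficit of an almost Euclidean ball linearly by a multiscale integral of the error of a splitting map. Burago, Ivanov and Kurylev \cite{BIK} prove spectral stability for nonlocal Laplacians at a fixed scale.
\item The lower volume bound cannot be dropped in Theorem \ref{thm:spec}, because under collapse the limit of the spectrum is not determined by the limit distance \cite{Fu}.
\item We do not know whether the constant in Theorem \ref{thm:vol} must depend on $V$, whether the logarithm in \eqref{eq:crit} is needed, or what the best exponent in \eqref{eq:crit} is for $n=3,4$.
\end{enumerate}

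\medskip
\noindent{\bf Strategy of proof}. We compare $M$ and $N$ through their distance functions $\sfd_z=\sfd(z,\cdot)$, which agree up to $O(\eps)$. By non-collapsing, at every point the unit vectors $\nabla\sfd_z$ fill a definite part of the unit sphere, so they determine the metric tensor in a stable way. The proof has three parts.

First, we show that these vector fields have bounded variation on average in $z$:
\begin{equation}\label{eq:bvintro}
\int_M|\nabla^2\sfd_z|(B_R(p))\,\d z\le CR^{n-1}
\end{equation}
(Theorem \ref{thm:bv}). Under a sectional curvature lower bound this follows from semiconcavity, as in Perelman's DC calculus \cite{Pe}. Under a Ricci bound we use the Riccati equation in the interior of minimizing geodesics, as in \cite{CoN}, together with the fact that short geodesics rarely fail to minimize. The link between the geodesic flow and the volume deficit of small balls comes from \cite{KLP}.

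Second, \eqref{eq:bvintro} allows us to treat distance functions as affine at the scale $\eps$, with errors of total size $O(\eps)$. This gives an approximate change of variables formula between $M$ and $N$, although no map is constructed (Proposition \ref{prop:cov}). The Jacobian in this formula depends on the choice of a projection from the space of distance functions to the tangent space. Because $|\nabla \sfd_z|=1$ on both manifolds, the projection can be chosen so that the Jacobian equals one to second order. Comparing volumes by embedding through distance functions and projecting back is an idea of Gromov \cite{Gr}, Ivanov \cite{Iv} and Burago-Ivanov \cite{BI}.

Third, another choice of projection compares Dirichlet energies. We obtain a linear operator from functions on $M$ to functions on $N$ which preserves energy and $L^q$-norms up to a relative error $\eps/\sigma$, for functions varying at scale $\sigma$ (Theorem \ref{thm:T}). We apply it to eigenfunctions and to the extremal functions of \eqref{eq:sob}.

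\section{Preliminaries}

Unless stated otherwise, $M\in\cM$, and the constants $C,c>0$ and those implicit in $O(\cdot)$ depend only on $n,D,V$. Integrals over $M$ are taken with respect to the volume measure. Estimates stated for radii at most $1$ extend to bounded radii by covering.

\subsection{Comparison geometry}
By the Bishop-Gromov inequality,
\begin{equation}\label{eq:ahl}
cr^n\le\vol(B_r(x))\le Cr^n,\qquad \forall r\le1 .
\end{equation}
Let $v(r)$ be the volume of a ball of radius $r$ in hyperbolic space. The \emph{volume deficit}
\[
\delta(x,r)\coloneqq1-\vol(B_r(x))/v(r)\in[0,1]
\]
is non-decreasing in $r$.

For $\theta$ in the unit tangent bundle $SM$, we write $\gamma_\theta$ for the geodesic with $\dot\gamma_\theta(0)=\theta$ and $\cut(\theta)$ for its cut time. The geodesic flow $\Phi_s$ preserves the Liouville measure $\cL$. We denote by $SU$ the unit vectors based in $U\subset M$. The function
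\[
\tau(\theta)\coloneqq\sup\{l>0\colon\gamma_\theta\text{ is minimizing on }[-l,l]\}
\]
is positive and satisfies $|\tau(\Phi_s\theta)-\tau(\theta)|\le|s|$.

Let $J_x(\xi)$ be the Jacobian of $\exp_x$ at $\xi$ if $|\xi|<\cut(\xi/|\xi|)$, and zero otherwise. Then $\int_MF=\int_{T_xM}F(\exp_x\xi)J_x(\xi)\,\d\xi$, and Bishop's inequality reads $J_x(\xi)\le(\sinh|\xi|/|\xi|)^{n-1}$. The difference of the two sides has integral $v(r)\delta(x,r)$ over $\{|\xi|<r\}$. Hence, for $r\le 1$,
\begin{align}
\int_{|\xi|<r}|1-J_x|\,\d\xi&\le Cr^n\big(\delta(x,r)+r^2\big),\label{eq:exp}\\
\mathcal H^{n-1}\big(\{\theta\in S_xM\colon\cut(\theta)<2r\}\big)&\le C\delta(x,3r).\label{eq:cut}
\end{align}

\subsection{Analytic estimates}
We use the following standard facts, for radii $r\le 1$ and times $t\le1$. They remain true if the metric is scaled up.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} Between two concentric balls whose radii, and the difference of whose radii, are comparable to $r$, there is a smooth cut-off function $\zeta$ with $r|\nabla\zeta|+r^2|\Delta\zeta|\le C$ \cite{CC0}.
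\item\label{A2} The heat kernel satisfies \cite{LY}
\[
p_t(x,y)\ge ct^{-\frac n2}e^{-C\sfd(x,y)^2/t},\qquad p_t(x,y)+\sqrt t\,|\nabla_xp_t(x,y)|\le Ct^{-\frac n2}e^{-c\,\sfd(x,y)^2/t}.
\]
The heat semigroup satisfies the Bakry-\'Emery bound $|\nabla P_tf|\le CP_t|\nabla f|$.
\item\label{A3} The local Poincar\'e inequality, the mean value inequality for harmonic functions, and the Harnack inequality at scale $r$ for positive $u$ with $|\Delta u|\le Cr^{-2}u$ hold with uniform constants. So do the global Sobolev inequality and the bound $\lambda_1\ge c$; see \cite{SC}. Moreover \cite{Ji},
\[
\sup_{B_r(x)}|\nabla u|\le \frac Cr\inf_{b\in\R}\fint_{B_{2r}(x)}|u-b|+Cr\sup_{B_{2r}(x)}|\Delta u|.
\]
\end{enumerate}

\subsection{Almost Euclidean balls}
We need two results from the structure theory.

\begin{theorem}\label{thm:struct}
There are $\delta_0,\rho_0\in(0,1)$, depending only on $n$, with the following property. Call $p\in M$ \emph{$\rho$-regular} if $\sfd_{GH}(B_{4\rho}(p),B^{\R^n}_{4\rho}(0))\le\delta_0\rho$.
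\begin{enumerate}[label={\rm\roman*)}]
\item If $\rho\le\rho_0$ and $p$ is $\rho$-regular, then for the metric $\rho^{-2}g$ there is a harmonic map $F\colon B_1(p)\to\R^n$ with
\[
\tfrac12\sfd(x,y)^{5/4}\le|F(x)-F(y)|\le2\sfd(x,y),\qquad\forall x,y\in B_1(p).
\]
\item If $\rho\le R\le1$, the points of a ball of radius $R$ which are not $\rho$-regular can be covered by $C(R/\rho)^{n-7/4}$ balls of radius $\rho$.
\end{enumerate}
\end{theorem}

Part i) is the canonical Reifenberg theorem of Cheeger, Jiang and Naber \cite[Section 7]{CJN}. Part ii) is the estimate of Cheeger and Naber \cite{ChN} for the $(n-2)$-th quantitative stratum, combined with the $\eps$-regularity theorem and the absence of codimension one singularities from \cite{CC1}. By \cite{CJN} it even holds with exponent $n-2$.

\section{Second order estimate for distance functions}

\subsection{Volume deficit}
It is proved in \cite{BMS} that $\int_{B_1(p)}\delta(x,r)\,\d x\le Cr$. We need an exponent larger than one. We obtain it from the entropy of the heat kernel \cite{Ni}, regarded as a function of the base point, as Bamler does for Ricci flows \cite{Ba}.

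\begin{proposition}\label{prop:def}
For all $p\in M$ and $0<r\le R\le1$,
\begin{equation}\label{eq:def}
\int_{B_R(p)}\delta(x,r)\,\d x\le CR^n(r/R)^{3/2}.
\end{equation}
\end{proposition}

\begin{proof}
Set
\[
\mathcal I_t(x)\coloneqq\int\frac{|\nabla_xp_t(x,y)|^2}{p_t(x,y)}\,\d y,\qquad \mathcal D_t\coloneqq(n-2t\,\mathcal I_t)^+\in[0,n].
\]

\noindent{\sc Step 1}. We claim that if $\rho\le\rho_0$ and $p$ is $\rho$-regular, then
\begin{equation}\label{eq:Dloc}
\int_{B_{\rho/4}(p)}\mathcal D_t\le C\rho^n(t/\rho^2)^{3/4},\qquad\forall t>0.
\end{equation}
Rescale so that $\rho=1$. We may assume $t\le1/100$. Take $F$ from Theorem \ref{thm:struct} and let $\Gamma_{ij}\coloneqq\la\nabla F_i,\nabla F_j\ra$. Let $\zeta$ be as in \ref{A1}, equal to $1$ on $B_{1/2}(p)$ and supported in $B_{3/4}(p)$.

The matrix $\Gamma$ is bounded, and by Bochner's formula $\frac12\Delta\Gamma+(n-1)\Gamma$ dominates the Gram matrix of the Hessians $\nabla^2F_i$. Integrating against a cut-off function we obtain $\int_{B_{3/4}(p)}(|\Delta\Gamma|+|\nabla\Gamma|^2)\le C$. Therefore $\|\Delta(\zeta^2\Gamma)\|_{L^1}\le C$, and $\|P_s(\zeta^2\Gamma)-\zeta^2\Gamma\|_{L^1}\le Cs$.

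For $x\in B_{1/4}(p)$ put $F_x\coloneqq\zeta\,(F-F(x))$ and
\[
K(x)\coloneqq\frac1{2t}\int F_x(y)\otimes F_x(y)\,p_t(x,y)\,\d y .
\]
The functions $\Delta F_x$ and $\Delta(F_x\otimes F_x)-2\zeta^2\Gamma$ are bounded and vanish on $B_{1/2}(p)$. By \ref{A2} and the identity $P_th=h+\int_0^tP_s\Delta h\,\d s$,
\[
\nabla P_tF_x(x)=\nabla F(x)+O(t),\qquad K(x)=\fint_0^tP_s(\zeta^2\Gamma)(x)\,\d s+O(t).
\]
In particular $\int_{B_{1/4}(p)}|K-\Gamma|\le Ct$.

Next we bound $K$ from below. Let $r=\sqrt t$. By invariance of domain and the lower bound on $F$, the set $F(B_r(x))$ contains the ball of radius $r^{5/4}/2$ centred at $F(x)$. For every unit vector $b\in\R^n$ the mean value inequality then gives $\fint_{B_{2r}(x)}|b\cdot F_x|^2\ge cr^{5/2}$. By \ref{A2}, $K(x)\ge ct^{1/4}\,{\rm Id}$.

For $\theta\in S_xM$, consider the function $y\mapsto\la\nabla_x\log p_t(x,y),\theta\ra$ in $L^2(p_t(x,y)\d y)$. Its scalar products with the components of $F_x$ form the vector $\d F(\theta)+O(t)$, and the Gram matrix of these components is $2tK(x)$. Bessel's inequality, summed over an orthonormal basis of vectors $\theta$, gives
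\[
2t\,\mathcal I_t\ge\tr\big(K^{-1}(\Gamma+O(t))\big)\ge n-Ct^{-1/4}\big(|K-\Gamma|+t\big).
\]
Integration over $B_{1/4}(p)$ proves \eqref{eq:Dloc}.

\smallskip
\noindent{\sc Step 2}. Now let $p$ be arbitrary. To each $x\in B_{2R}(p)$ assign the largest number $\rho=2^{-i}\rho_0R$, $i\ge0$, for which $x$ is $\rho$-regular. By Theorem \ref{thm:struct} ii), the set of points with a given $\rho$ is covered by $C(R/\rho)^{n-7/4}$ balls of radius $\rho/4$ centred in that set. Thus
\begin{equation}\label{eq:Dglob}
\int_{B_{2R}(p)}\mathcal D_t\le CR^{n-7/4}t^{3/4}\sum_\rho\rho^{1/4}\le CR^{n-3/2}t^{3/4}.
\end{equation}

\noindent{\sc Step 3}. Define
\[
\mathcal N(x,t)\coloneqq\int p_t(x,y)\log p_t(x,y)\,\d y+\frac n2\log(4\pi et).
\]
Then $(\partial_t-\Delta_x)\mathcal N=\frac n{2t}-\mathcal I_t\le \mathcal D_t/(2t)$. Also $\mathcal N\le C$ for $t\le1$ by \ref{A2}, and $\mathcal N(x,t)\to0$ as $t\downarrow0$ by the short time expansion of the heat kernel.

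The Laplacian comparison $\Delta\sfd_x^2\le2n+C\sfd_x^2$ gives $P_t\sfd_x^2(x)\le2nt+Ct^2$. By Jensen's inequality,
\[
\mathcal N(x,t)\ge-\log\Big((4\pi t)^{-\frac n2}\int e^{-\sfd_x^2/4t}\Big)-Ct .
\]
Since $\delta(x,\cdot)$ is non-decreasing, the argument of the logarithm is
\[
(4\pi t)^{-\frac n2}\int_0^\infty\frac s{2t}e^{-s^2/4t}v(s)\big(1-\delta(x,s)\big)\d s\le1+Ct-c\,\delta(x,\sqrt t).
\]
Hence $\mathcal N(x,t)\ge c\,\delta(x,\sqrt t)-Ct$, and in particular $|\mathcal N|\le C$.

Let $\zeta$ be a cut-off function between $B_R(p)$ and $B_{2R}(p)$. By \eqref{eq:Dglob},
\[
\frac{\d}{\d t}\int\zeta\,\mathcal N(\cdot,t)\le CR^{n-2}+CR^{n-3/2}t^{-1/4}.
\]
Integrating from $0$ to $r^2$ we obtain \eqref{eq:def}.
\end{proof}

\begin{corollary}\label{cor:tau}
For $R\le1$ and $r>0$ we have $\cL(\{\theta\in SB_R(p)\colon\tau(\theta)<r\})\le CR^n(r/R)^{3/2}$.
\end{corollary}

\begin{proof}
We may assume $3r\le R$. If $\tau(\theta)<r$, then $\Phi_{-r}\theta$ lies in $SB_{2R}(p)$ and has cut time less than $2r$. Now use the invariance of $\cL$, \eqref{eq:cut} and \eqref{eq:def}.
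\end{proof}

\subsection{Total variation of the Hessian}
The function $\sfd_z$ is of class $W^{2,1}$ near $z$. Away from $z$ it is locally semiconcave, and it is smooth off the cut locus, which is a null set. So its distributional Hessian is a measure with non-positive singular part. We write $|\nabla^2\sfd_z|$ for its total variation.

\begin{theorem}\label{thm:bv}
Estimate \eqref{eq:bvintro} holds for all $p\in M$ and $R\le1$.
\end{theorem}

\begin{proof}
For $\theta\in S_xM$ and $0<s<\cut(-\theta)$, let $H(\theta,s)$ be the Hessian at $x$ of the distance from $\gamma_\theta(-s)$. By the triangle inequality, the quadratic form $H(\theta,s)$ is non-increasing in $s$. Set
\[
k_\ell(\theta)\coloneqq\inf\{|H(\theta,s)|\colon0<s\le\ell,\ s<\cut(-\theta)\}.
\]

\noindent{\sc Step 1}. We show that $\int_{SB_R(p)}k_R\,\d\cL\le CR^{n-1}$.

Suppose that $\gamma_\theta$ is minimizing on $[0,2l]$, with $l\le1$, and put $h(s)\coloneqq\tr H(\Phi_s\theta,s)$. The Laplacian comparison gives $h(l/2)\le C/l$. It also gives $h(l)\ge-C/l$, because the sum of the distances from $\gamma_\theta(0)$ and $\gamma_\theta(2l)$ has a minimum at $\gamma_\theta(l)$. The Riccati inequality $h'(s)+|H(\Phi_s\theta,s)|^2\le n-1$ then yields
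\begin{equation}\label{eq:ric}
\fint_{l/2}^l|H(\Phi_s\theta,s)|\,\d s\le C/l .
\end{equation}

Let $l_i\coloneqq2^{-i}R$, and split $SB_R(p)$ into the sets $E_0\coloneqq\{\tau\ge2R\}$ and $E_i\coloneqq\{2l_i\le\tau<4l_i\}$, $i\ge1$. Let $E_i'$ be the set of $\theta\in SB_{2R}(p)$ with $\cut(\theta)\ge2l_i$ and, if $i\ge1$, with $\tau(\theta)<5l_i$. Then $\Phi_{-s}E_i\subset E_i'$ for $s\in[0,l_i]$. By the invariance of $\cL$, \eqref{eq:ric} and Corollary \ref{cor:tau},
\[
\int_{E_i}k_R\,\d\cL\le\fint_{l_i/2}^{l_i}\int_{E_i}|H(\theta,s)|\,\d\cL\,\d s\le\int_{E_i'}\fint_{l_i/2}^{l_i}|H(\Phi_s\theta,s)|\,\d s\,\d\cL\le CR^{n-1}2^{-i/2}.
\]
Summing over $i$ proves the claim.

\smallskip
\noindent{\sc Step 2}. If $\ell\ge R$ then $k_\ell\le k_R$. If $\ell<R$, we cover $B_R(p)$ by $C(R/\ell)^n$ balls of radius $\ell$. In both cases Step 1 gives $\int_{SB_R(p)}k_\ell\,\d\cL\le CR^n/\min\{\ell,R\}$.

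Put $\kappa_z(x)\coloneqq k_{\sfd_z(x)}(\nabla\sfd_z(x))$. Integrating in $z$ with polar coordinates centred at $x$, we find
\begin{equation}\label{eq:kappa}
\int_M\int_{B_{2R}(p)}\kappa_z(x)\,\d x\,\d z\le C\int_0^D\frac{R^n\ell^{n-1}}{\min\{\ell,R\}}\,\d\ell\le CR^{n-1}.
\end{equation}
By the monotonicity of $H$ and the sign of the singular part, $\kappa_zg\,\vol-\nabla^2\sfd_z$ is a non-negative tensor-valued measure. Its total variation is at most its trace, so $|\nabla^2\sfd_z|\le2n\kappa_z\vol-\Delta\sfd_z$. Testing with a cut-off function $\zeta$ between $B_R(p)$ and $B_{2R}(p)$ gives
\[
|\nabla^2\sfd_z|(B_R(p))\le2n\int_{B_{2R}(p)}\kappa_z+\int|\nabla\zeta| .
\]
Together with \eqref{eq:kappa}, this proves \eqref{eq:bvintro}.
\end{proof}

\section{Comparison of nearby manifolds}\label{sec:comp}

In this section $M,N\in\cM$ are isometrically embedded in a metric space $Z=M\cup N$, at Hausdorff distance less than $\eps\le1$. A prime indicates an object on $N$.

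\subsection{Distance coordinates}
Let $\Omega\coloneqq\{(x,y)\in M\times N\colon\sfd(x,y)<2\eps\}$, and consider on $\Omega$ the measures
\[
\d m\coloneqq\frac{\d x\,\d y}{\vol(B_{2\eps}(x)\cap N)},\qquad\d m'\coloneqq\frac{\d x\,\d y}{\vol(B_{2\eps}(y)\cap M)} .
\]
The first marginal of $m$ is the volume measure of $M$, and the second marginal of $m'$ is that of $N$. By \eqref{eq:ahl}, $cm\le m'\le Cm$.

We also use $\Omega$ as an index set, with the probability measure $\pi\coloneqq m/\vol(M)$. For $z=(z_1,z_2)\in\Omega$ we now write
\[
\sfd_z\coloneqq\sfd(z_1,\cdot),\quad e_z\coloneqq\nabla\sfd_z\quad\text{on }M,\qquad\qquad \sfd_z'\coloneqq\sfd(z_2,\cdot),\quad e_z'\coloneqq\nabla\sfd'_z\quad\text{on }N.
\]
At every point these unit vectors are defined for $\pi$-a.e.\ $z$. Moreover,
\begin{equation}\label{eq:close}
|\sfd_z'(y)-\sfd_z(x)|\le\sfd(x,y)+2\eps .
\end{equation}

The marginals of $\pi$ have bounded density. By Bishop's inequality, for every $x$ the law of $z\mapsto e_z(x)$ therefore has density at most $C$ on $S_xM$. If $P$ is a linear or quadratic form of norm one, the subset $\{|P|<t\}$ of the sphere has measure tending to zero with $t$, uniformly in $P$. Hence
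\begin{equation}\label{eq:nondeg}
\int|P(e_z(x))|\,\d\pi\ge c|P|\qquad\text{for all linear or quadratic forms $P$ on }T_xM .
\end{equation}
It follows that the operators
\[
Q\coloneqq\int e_z\otimes e_z\,\d\pi,\qquad\sfM b\coloneqq\int b(e_z,e_z)\,e_z\otimes e_z\,\d\pi,
\]
acting on vectors and on symmetric $2$-tensors respectively, have inverses bounded by $C$ at every point. The same holds on $N$.

For $(x,y)\in M\times N$ define the \emph{tilt}
\[
\alpha(x,y)\coloneqq\min\big\{\|Ue'_z(y)-e_z(x)\|_{L^2(\pi)}\colon\ U\colon T_yN\to T_xM\text{ a linear isometry}\big\}.
\]

\begin{lemma}\label{lem:alg}
For every linear map $E\colon T_xM\to T_yN$ we have $\alpha\le C\|e_z'-Ee_z\|_{L^2(\pi)}$. Moreover, if $W\coloneqq\int e_z'\otimes e_z\,\d\pi\colon T_xM\to T_yN$, then
\begin{equation}\label{eq:cos}
(\det W)^2\le(1-c\alpha^2)\det Q\det Q'.
\end{equation}
\end{lemma}

\begin{proof}
The norm of $w_z\coloneqq e_z'-Ee_z$ is minimal for $E=WQ^{-1}$, so it suffices to consider this $E$, which is bounded. Since $|e_z|=|e_z'|$, we have $|Ee_z|^2-|e_z|^2=O(|w_z|)$. By \eqref{eq:nondeg}, $|E^*E-{\rm Id}|\le C\|w\|_{L^2(\pi)}$. Thus $E$ is within $C\|w\|_{L^2(\pi)}$ of an isometry, and the first claim follows.

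By orthogonality, $Q'=WQ^{-1}W^*+\Sigma$ with $\Sigma\coloneqq\int w_z\otimes w_z\,\d\pi$. Hence
\[
\frac{(\det W)^2}{\det Q\det Q'}=\det\big({\rm Id}-Q'^{-1/2}\Sigma\,Q'^{-1/2}\big).
\]
The eigenvalues of $Q'^{-1/2}\Sigma\, Q'^{-1/2}$ lie in $[0,1]$. Since $Q'\le{\rm Id}$, their sum is at least $\tr\Sigma\ge c\alpha^2$. This proves \eqref{eq:cos}.
\end{proof}

We now define the operator which transfers functions from $M$ to $N$. For $f\in C^\infty(M)$ put
\[
a_z\coloneqq\la Q^{-1}\nabla f,e_z\ra,\qquad\text{so that}\qquad\int a_ze_z\,\d\pi=\nabla f .
\]
The function
\[
\ell_x(y)\coloneqq f(x)+\int a_z(x)\big(\sfd_z'(y)-\sfd_z(x)\big)\,\d\pi
\]
is a first order Taylor polynomial of $f$ at $x$, evaluated at $y\in N$. We set
\begin{equation}\label{eq:T}
\sfT f(y)\coloneqq\int_Mk(x,y)\,\ell_x(y)\,\d x,\qquad k(x,y)\coloneqq\frac{(2\eps-\sfd(x,y))^+}{\int_M(2\eps-\sfd(\tilde x,y))^+\d\tilde x}.
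\end{equation}
Then $\sfT$ is linear and $\sfT f$ is Lipschitz on $N$. By \eqref{eq:ahl}, $k+\eps|\nabla_yk|\le C\eps^{-n}$.

\subsection{Affine approximation}\label{sec:loc}
Until the end of Section \ref{sec:comp} we fix $p\in M$ and $R\le1/10$, and write $B_r$ for the ball $B_r(p)$ of $Z$. We also fix $\chi\colon Z\to[0,1]$ and $f\in C^\infty(M)$ such that
\begin{equation}\label{eq:hyp}
\chi=0\text{ outside }B_R,\qquad\Lip(\chi)\le\frac1R,\qquad\sup_{B_{4R}\cap M}|\nabla f|\le1,\qquad\int_{B_{4R}\cap M}|\nabla^2f|\le R^{n-1}.
\end{equation}
Let $\varrho\coloneqq L\eps$, where $L=L(n,D,V)\ge10$ will be chosen below, and assume $\varrho\le R$.

Let $x\in B_{2R}\cap M$ and $\xi\in T_xM$ with $|\xi|<\varrho$. Denote by $\mathcal P_\xi$ the parallel transport from $\exp_x\xi$ back to $x$ along $s\mapsto\exp_x(s\xi)$. For a family $X=(X_z)$ of tensor fields, set
\[
{\rm osc}_X(x,\xi)\coloneqq\int|\mathcal P_\xi X_z(\exp_x\xi)-X_z(x)|\,\d\pi .
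\]
Our error terms are
\begin{gather*}
\omega\coloneqq{\rm osc}_e+{\rm osc}_{\nabla f},\qquad\bar\omega(x,\xi)\coloneqq\omega(x,\xi)+\int_0^1\omega(x,s\xi)\,\d s,\\
\beta(x)\coloneqq\delta(x,\varrho)+\frac\varrho R+\fint_{|\xi|<\varrho}\bar\omega(x,\xi)\,\d\xi .
\end{gather*}
On $N$ we define $\omega'\coloneqq{\rm osc}_{e'}$, and then $\bar\omega'$ and $\beta'$ in the same way. Integration along $s\mapsto\exp_x(s\xi)$ gives
\begin{equation}\label{eq:taylor}
\int\big|\sfd_z(\exp_x\xi)-\sfd_z(x)-\la e_z(x),\xi\ra\big|\,\d\pi+\big|f(\exp_x\xi)-f(x)-\d f(\xi)\big|\le\varrho\,\bar\omega(x,\xi).
\end{equation}

For a smooth vector field $X$ and $0<s<R$, the invariance of $\cL$ gives
\[
\int_{S(B_{2R}\cap M)}|\mathcal P_{s\theta}X(\gamma_\theta(s))-X(\gamma_\theta(0))|\,\d\cL\le Cs\,|\nabla X|(B_{3R}\cap M).
\]
This extends to $BV$ fields by approximation. Theorem \ref{thm:bv}, Proposition \ref{prop:def} and \eqref{eq:hyp} then give
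\begin{equation}\label{eq:beta}
\int_{B_{2R}\cap M}\beta+\int_{B_{2R}\cap N}\beta'\le C\varrho R^{n-1}.
\end{equation}

\begin{lemma}\label{lem:good}
There are $C$, independent of $L$, and $\eta_L=\eta_L(n,D,V)>0$ with the following property. If $(x,y)\in\Omega$, $x,y\in B_{2R}$ and $\beta(x)+\beta'(y)\le\eta_L$, then $\alpha(x,y)\le CL^{-1/2}$.
\end{lemma}

\begin{proof}
Call $\xi\in T_xM$, $|\xi|<\varrho$, \emph{accurate} if $\varrho\,\bar\omega(x,\xi)\le\eps$, and similarly in $T_yN$. By Chebyshev's inequality, the vectors which are not accurate have measure at most $CL^{n+1}\eta_L\eps^n$. Since $J_x\le C$ on $\{|\xi|<\varrho\}$, for small $\eta_L$ every $\eps$-ball of $M$ contained in $B_\varrho(x)$ contains a point $\exp_x\xi$ with $\xi$ accurate.

For small $\eta_L$ we can also choose accurate vectors $\xi_1',\dots,\xi_n'\in T_yN$ within distance $\varrho/(10n)$ of the vectors of an orthogonal basis of length $\varrho/2$. By the previous paragraph there are accurate $\xi_i\in T_xM$ with $\sfd(\exp_x\xi_i,\exp_y\xi_i')<2\eps$. From \eqref{eq:close} and \eqref{eq:taylor},
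\[
\int|\la e_z'(y),\xi_i'\ra-\la e_z(x),\xi_i\ra|\,\d\pi\le10\eps .
\]
The integrand is at most $2\varrho$, so its $L^2(\pi)$-norm is at most $C\varrho L^{-1/2}$. Define $E$ by $E^*\xi_i'=\xi_i$. Then $\|e_z'-Ee_z\|_{L^2(\pi)}\le CL^{-1/2}$, and Lemma \ref{lem:alg} applies.
\end{proof}

We call the pairs $(x,y)$ satisfying the assumptions of Lemma \ref{lem:good} \emph{good}.

\subsection{Change of variables}
Consider the three families of vector fields on $M$
\[
\psi_z^0\coloneqq Q^{-1}e_z,\qquad\psi_z^1\coloneqq(\sfM^{-1}g)(e_z,e_z)\,e_z,\qquad\psi_z^2\coloneqq\big(\sfM^{-1}(g-\d f\otimes\d f)\big)(e_z,e_z)\,e_z+a_z\nabla f .
\]
Each $\psi=\psi^i$ satisfies, in $B_{3R}$,
\begin{equation}\label{eq:dual}
\int\psi_z\la e_z,\xi\ra\,\d\pi=\xi,\qquad|\psi_z|\le C,\qquad{\rm osc}_\psi\le C\omega,
\end{equation}
with $C$ independent of $L$. The identity follows from the definitions. The bounds hold because $\psi$ is built from $e$ and $\nabla f$ by products, contractions, integration in $z$ and inversion of uniformly invertible operators, and these operations commute with parallel transport. For the same reason $|a_z|\le C$ and ${\rm osc}_a\le C\omega$.

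To $\psi$ we associate the linear map $A(x,y)\colon T_yN\to T_xM$ and the truncated Jacobian $j(x,y)$ given by
\[
A(x,y)\xi'\coloneqq\int\psi_z(x)\la e_z'(y),\xi'\ra\,\d\pi,\qquad j\coloneqq\min\{2^n,|\det A|^{-1}\}.
\]
We write $j^i$ for the Jacobian associated with $\psi^i$. Exchanging $M$ and $N$, we write $j'$ for the one associated with $Q'^{-1}e_z'$.

Let $U$ be optimal in the definition of $\alpha$, and put $u_z\coloneqq Ue_z'(y)-e_z(x)$. Then
\begin{equation}\label{eq:A}
AU^{-1}={\rm Id}+\int\psi_z\otimes u_z\,\d\pi,\qquad\text{hence}\qquad j=1-\int\la\psi_z,u_z\ra\,\d\pi+O(\alpha^2).
\end{equation}
The second formula is the expansion of the determinant if $\alpha$ is small, and it is trivial otherwise. Finally, define
\[
\Pi(x,y)\coloneqq\int\psi_z(x)\big(\sfd_z'(y)-\sfd_z(x)\big)\,\d\pi\in T_xM .
\]
By \eqref{eq:close}, $|\Pi|\le C_1\eps$ at pairs of $\Omega$ lying in $B_{3R}$, with $C_1$ independent of $L$.

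We now fix $L\ge 4C_1+10$ so large that, at good pairs, $A$ is within $1/2$ of an isometry in operator norm for each of the four families above. This is possible by Lemma \ref{lem:good} and \eqref{eq:A}. From now on constants may depend on $L$, and
\[
X\simeq Y\qquad\text{means}\qquad|X-Y|\le C\eps R^{n-1}.
\]

\begin{proposition}[Approximate change of variables]\label{prop:cov}
Let $G(x,y)$ be a Borel function on $M\times N$. Suppose that $|G|\le C$ for $x,y\in B_{3R}$, and that
\begin{equation}\label{eq:G}
|G(\exp_x\xi,y)-G(x,y)|\le C\omega(x,\xi),\qquad|G(x,\exp_y\xi')-G(x,y)|\le C\omega'(y,\xi')
\end{equation}
for $x,y\in B_{2R}$ and $|\xi|,|\xi'|<\varrho$. Then, for $i=0,1,2$,
\begin{equation}\label{eq:cov}
\int\chi(x)\,G\,j^i\,\d m\simeq\int\chi(y)\,G\,\d m',\qquad\qquad\int\chi(y)\,G\,j'\,\d m'\simeq\int\chi(x)\,G\,\d m .
\end{equation}
\end{proposition}

\begin{proof}
We prove the first formula; the proof of the second is symmetric. Fix a Lipschitz function $\kappa\ge0$ on $[0,\infty)$, supported in $[0,1]$, with $\int_{\R^n}\kappa(|\xi|)\,\d\xi=1$. Let $\kappa_\eps(\xi)\coloneqq\eps^{-n}\kappa(|\xi|/\eps)$ and
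\[
w(x,y)\coloneqq\kappa_\eps(\Pi(x,y))\,{\bf 1}_{\{\sfd(x,y)<\varrho/2\}} .
\]
Since $0\le w\le C\eps^{-n}$ and $\Lip(\chi)\le1/R$,
\begin{equation}\label{eq:swap}
\iint\chi(x)\,G\,w\,\d y\,\d x\simeq\iint\chi(y)\,G\,w\,\d x\,\d y .
\end{equation}
We compute the two inner integrals.

\smallskip
\noindent{\sc Step 1}. Let $(x_0,y)\in\Omega$ with $y\in B_R$. The function $w(\cdot,y)$ is supported in $B_\varrho(x_0)$. For $x=\exp_{x_0}\xi$ with $|\xi|<\varrho$, it follows from \eqref{eq:close}, \eqref{eq:taylor} and \eqref{eq:dual} that
\[
\mathcal P_\xi\Pi(x,y)=\int\psi_z(x_0)\big(\sfd_z'(y)-\sfd_z(x)\big)\d\pi+O\big(\varrho\,\omega(x_0,\xi)\big)=\Pi(x_0,y)-\xi+O\big(\varrho\,\bar\omega(x_0,\xi)\big).
\]
Using \eqref{eq:exp}, \eqref{eq:G} and the Lipschitz bound for $\kappa$, we get
\[
\int_MG\,w\,\d x=G(x_0,y)\int_{|\xi|<\varrho}\kappa_\eps\big(\Pi(x_0,y)-\xi\big){\bf 1}_{\{\sfd(\exp_{x_0}\xi,y)<\varrho/2\}}\d\xi+O(\beta(x_0)).
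\]
The first factor of the integrand is supported in $|\xi|\le(C_1+1)\eps$. By the choice of $L$, the indicator equals one there. So
\[
\int_MG\,w\,\d x=G(x_0,y)+O(\beta(x_0)).
\]
Multiply by $\chi(y)$ and integrate with respect to $m'(\d x_0,\d y)$. By \eqref{eq:beta}, the right-hand side of \eqref{eq:swap} is $\simeq\int\chi(y)G\,\d m'$.

\smallskip
\noindent{\sc Step 2}. Let $(x,y_0)\in\Omega$ with $x\in B_R$. For $y=\exp_{y_0}\xi'$, the analogue of \eqref{eq:taylor} on $N$ gives
\[
\Pi(x,y)=\Pi(x,y_0)+A(x,y_0)\xi'+O\big(\varrho\,\bar\omega'(y_0,\xi')\big).
\]
As in Step 1,
\[
\int_NG\,w\,\d y=G(x,y_0)\int_{|\xi'|<\varrho}\kappa_\eps\big(\Pi(x,y_0)+A\xi'\big){\bf 1}_{\{\sfd(x,\exp_{y_0}\xi')<\varrho/2\}}\d\xi'+O(\beta'(y_0)).
\]
If $(x,y_0)$ is good, the first factor of the integrand is supported in $|\xi'|\le2(C_1+1)\eps$, where again the indicator equals one. The integral is then $|\det A|^{-1}=j$. If $(x,y_0)$ is not good, all the terms are bounded and $\beta(x)+\beta'(y_0)>\eta_L$. In both cases
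\[
\int_NG\,w\,\d y=G(x,y_0)\,j(x,y_0)+O\big(\beta(x)+\beta'(y_0)\big).
\]
Multiply by $\chi(x)$ and integrate with respect to $m(\d x,\d y_0)$. By \eqref{eq:beta}, the left-hand side of \eqref{eq:swap} is $\simeq\int\chi(x)Gj\,\d m$.
\end{proof}

\subsection{Volume and energy}

\begin{proposition}\label{prop:local}
Assume \eqref{eq:hyp} and $L\eps\le R\le1/10$. Then
\begin{equation}\label{eq:local}
\int_N\chi\simeq\int_M\chi,\qquad\qquad\int_N\chi\,|\nabla\sfT f|^2\simeq\int_M\chi\,|\nabla f|^2 .
\end{equation}
\end{proposition}

\begin{proof}
{\sc Step 1}. We first bound the tilt. The function $t\mapsto\min\{2^n,1/|t|\}$ is Lipschitz, so $G=j'$ satisfies \eqref{eq:G}. Applying \eqref{eq:cov} with $G=j'$ and then with $G=1$,
\[
\int\chi(x)\,j^0j'\,\d m\simeq\int\chi(y)\,j'\,\d m'\simeq\int\chi(x)\,\d m .
\]
At good pairs, \eqref{eq:cos} gives $j^0j'=\det Q\det Q'/(\det W)^2\ge1+c\alpha^2$. By \eqref{eq:beta}, the pairs with $x\in B_R$ which are not good have $m$-measure at most $C\eps R^{n-1}$. Therefore
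\begin{equation}\label{eq:tilt}
\int\chi(x)\,\alpha^2\,\d m\le C\eps R^{n-1}.
\end{equation}

\noindent{\sc Step 2}. Both $e_z$ and $e_z+u_z$ are unit vectors, so
\[
\la e_z,u_z\ra=-\tfrac12|u_z|^2 .
\]
Hence the terms of $\psi_z$ which are multiples of $e_z$ contribute only $O(\alpha^2)$ to \eqref{eq:A}. This gives
\begin{equation}\label{eq:j}
j^1=1+O(\alpha^2),\qquad j^2=1-\Big\la\nabla f,\int a_zu_z\,\d\pi\Big\ra+O(\alpha^2).
\end{equation}
By \eqref{eq:cov} and \eqref{eq:tilt}, $\int_N\chi\simeq\int\chi(x)j^1\,\d m\simeq\int_M\chi$. This is the first formula in \eqref{eq:local}.

\smallskip
\noindent{\sc Step 3}. The function $G(x,y)\coloneqq|\int a_z(x)e_z'(y)\,\d\pi|^2$ satisfies the assumptions of Proposition \ref{prop:cov}. By \eqref{eq:j},
\[
G=\Big|\nabla f+\int a_zu_z\,\d\pi\Big|^2=|\nabla f|^2+2(1-j^2)+O(\alpha^2).
\]
Using \eqref{eq:cov} for $j^1$ and for $j^2$, together with \eqref{eq:tilt} and Step 2, we find
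\begin{equation}\label{eq:Gint}
\int\chi(y)\,G\,\d m'\simeq\int\chi(x)\,G\,\d m\simeq\int_M\chi|\nabla f|^2+2\Big(\int_M\chi-\int_N\chi\Big)\simeq\int_M\chi|\nabla f|^2 .
\end{equation}

\noindent{\sc Step 4}. It remains to compare $G$ with $|\nabla\sfT f|^2$. Since $\int_Mk(x,y)\,\d x=1$, for a.e.\ $y\in B_R\cap N$ and every $x_0$ with $(x_0,y)\in\Omega$ we have
\[
\nabla\sfT f(y)=\int_Mk(x,y)\int a_z(x)e_z'(y)\,\d\pi\,\d x+\int_M\big(\ell_x(y)-\ell_{x_0}(y)\big)\nabla_yk(x,y)\,\d x .
\]
For $x=\exp_{x_0}\xi$ with $|\xi|<\varrho$,
\[
\ell_x(y)-\ell_{x_0}(y)=f(x)-f(x_0)-\int a_z(x_0)\big(\sfd_z(x)-\sfd_z(x_0)\big)\d\pi+O\big(\varrho\,\omega(x_0,\xi)\big)=O\big(\varrho\,\bar\omega(x_0,\xi)\big).
\]
Here we used ${\rm osc}_a\le C\omega$, then \eqref{eq:taylor} and $\int a_ze_z\,\d\pi=\nabla f$. Therefore
\[
\nabla\sfT f(y)=\int a_z(x_0)e_z'(y)\,\d\pi+O(\beta(x_0)).
\]
All the terms are bounded, so $|\nabla\sfT f(y)|^2=G(x_0,y)+O(\beta(x_0))$. Multiply by $\chi(y)$, integrate with respect to $m'$, and use \eqref{eq:beta} and \eqref{eq:Gint}.
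\end{proof}

\section{Proof of the main results}

\subsection{Stability of the volume}
For $L\eps\le R\le1/10$, let $\{p_i\}$ be a maximal $R/4$-separated subset of $M$. The balls $B_{R/2}(p_i)$ cover $M\cup N$, and the balls $B_R(p_i)$ have bounded overlap. So there is a partition of unity $\{\chi_i\}$ on $M\cup N$ with $\chi_i=0$ outside $B_R(p_i)$ and $\Lip(\chi_i)\le C/R$.

\begin{proof}[Proof of Theorem \ref{thm:vol}]
Take $R=1/10$. If $L\eps>R$, then \eqref{eq:vol} is trivial. Otherwise apply the first formula in \eqref{eq:local}, with $f=0$, to suitable multiples of $\chi_i\phi^\pm$, and sum over $i$. The first assertion of the theorem follows by taking $\phi=1$ and letting $\eps\downarrow\sfd_{GH}(M,N)$.
\end{proof}

The same partition of unity gives the global form of Proposition \ref{prop:local}. For $\sigma>0$ set
\[
\mathcal A_\sigma f(x)\coloneqq\sup_{B_\sigma(x)}\big(|\nabla f|+\sigma|\Delta f|\big),\qquad\mathcal B_\sigma f(x)\coloneqq\sup_{B_\sigma(x)}\big(|f|+\sigma|\nabla f|\big).
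\]

\begin{theorem}\label{thm:T}
Let $M,N\in\cM$ with $\sfd_{GH}(M,N)<\eps$. There is a linear map $\sfT$ from $C^\infty(M)$ to the Lipschitz functions on $N$ such that, for all $\sigma\in[10L\eps,1]$ and $q\in[2,6]$,
\begin{align}
\Big|\int_N|\nabla\sfT f|^2-\int_M|\nabla f|^2\Big|&\le C\,\frac\eps\sigma\int_M(\mathcal A_\sigma f)^2,\label{eq:T1}\\
\Big|\int_N|\sfT f|^q-\int_M|f|^q\Big|&\le C\,\frac\eps\sigma\int_M(\mathcal B_\sigma f)^q.\label{eq:T2}
\end{align}
\end{theorem}

\begin{proof}
Let $\sfT$ be given by \eqref{eq:T} and take $R=\sigma/10$. Let $A_i$ and $b_i$ be the suprema of $|\nabla f|+R|\Delta f|$ and of $|f|+R|\nabla f|$ on $B_{8R}(p_i)\cap M$. On $B_R(p_i)\cap M$ we have $A_i\le\mathcal A_\sigma f$ and $b_i\le\mathcal B_\sigma f$. Hence
\[
R^n\sum_iA_i^2\le C\int_M(\mathcal A_\sigma f)^2,\qquad R^n\sum_ib_i^q\le C\int_M(\mathcal B_\sigma f)^q .
\]

Bochner's formula, integrated against a cut-off function, gives $\int_{B_{4R}(p_i)\cap M}|\nabla^2f|^2\le CA_i^2R^{n-2}$. So \eqref{eq:hyp} holds for $\chi_i/C$ and $f/(CA)$, for any $A>A_i$. By Proposition \ref{prop:local},
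\[
\Big|\int_N\chi_i|\nabla\sfT f|^2-\int_M\chi_i|\nabla f|^2\Big|\le C\eps R^{n-1}A_i^2 .
\]
Summing over $i$ gives \eqref{eq:T1}.

Next, extend the restriction of $f$ to $B_{2R}(p_i)\cap M$ to a function $f_i$ on $M\cup N$ with $|f_i|\le b_i$ and $\Lip(f_i)\le b_i/R$. By \eqref{eq:close} and \eqref{eq:T}, $|\sfT f-f_i|\le C\eps b_i/R$ on $B_R(p_i)\cap N$. The first formula in \eqref{eq:local}, applied to a multiple of $\chi_i|f_i|^q$, then gives
\[
\Big|\int_N\chi_i|\sfT f|^q-\int_M\chi_i|f|^q\Big|\le C\eps R^{n-1}b_i^q .
\]
Summing over $i$ gives \eqref{eq:T2}.
\end{proof}

\subsection{Stability of the spectrum}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
Let $\eps>\sfd_{GH}(M,N)$ and $\lambda\coloneqq\lambda_k(M)$. By symmetry it suffices to show that
\begin{equation}\label{eq:spec}
\lambda_k(N)^{-1/2}\ge\lambda^{-1/2}-C\eps .
\end{equation}
Put $\sigma\coloneqq\min\{1,\lambda^{-1/2}\}$. Since $\lambda\ge c$, we have $\lambda^{-1/2}\le C\sigma$. So \eqref{eq:spec} is trivial unless $\eps/\sigma$ is small, which we assume.

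Let $f$ lie in the span $E$ of the eigenfunctions of $M$ for $\lambda_0,\dots,\lambda_k$, with $\|f\|_{L^2}=1$. Write $f=P_{\sigma^2}h$ with $h\in E$. Then $\|h\|_{L^2}\le e$, $\|\nabla h\|_{L^2}\le e\sqrt\lambda$ and $\|\Delta h\|_{L^2}\le e\lambda$. By \ref{A2}, for every $\phi\in L^2(M)$,
\[
\int_M\sup_{B_\sigma(x)}|P_{\sigma^2}\phi|^2\,\d x\le C\int_M\phi^2 .
\]
Applying this to $h$, $|\nabla h|$ and $\Delta h$, we find $\int(\mathcal A_\sigma f)^2\le C\lambda$ and $\int(\mathcal B_\sigma f)^2\le C$. By Theorem \ref{thm:T},
\[
\int_N|\nabla\sfT f|^2\le\lambda(1+C\eps/\sigma),\qquad\int_N|\sfT f|^2\ge1-C\eps/\sigma .
\]
Thus $\sfT$ is injective on $E$, and the min-max principle gives $\lambda_k(N)\le\lambda(1+C\eps/\sigma)$. This implies \eqref{eq:spec}.
\end{proof}

\subsection{Stability of the Sobolev constants}
Here $n\ge3$, and constants may also depend on $\Lambda$. By \ref{A3} and by testing with constants, $c\le\sfS_q(M)\le C$ for all $q\in(2,2^*]$.

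For $q<2^*$ write $\eta\coloneqq2^*-q$. Inequality \eqref{eq:sob} has a smooth positive extremal function $u=u_q$, which satisfies
\begin{equation}\label{eq:EL}
-\Delta u+\Lambda u=\sfS_q(M)\,u^{q-1},\qquad\|u\|_{L^q}=1 .
\end{equation}
Its concentration scale is $\sigma\coloneqq\min\{1,\|u\|_{L^\infty}^{-(q-2)/2}\}$. Since $|\Delta u|\le C\sigma^{-2}u$, Harnack's inequality gives
\begin{equation}\label{eq:harnack}
\sup_{B_{2\sigma}(x)}u\le Cu(x),\qquad\forall x\in M .
\end{equation}
In Appendix \ref{app:conc} we prove the following bound, where $a$ is as in Theorem \ref{thm:sob}.

\begin{lemma}\label{lem:conc}
We have $\sigma\ge c\,\eta^a$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:sob}]
{\sc Step 1}. Let $q<2^*$. By \eqref{eq:harnack} and \ref{A3}, $\mathcal B_\sigma u\le Cu$. By \eqref{eq:EL} and \eqref{eq:harnack},
\[
\sigma^2\sup_{B_{2\sigma}(x)}|\Delta u|^2\le C(u^2+u^q)(x).
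\]
The gradient estimate and the Poincar\'e inequality then give
\[
(\mathcal A_\sigma u)^2(x)\le C\fint_{B_{2\sigma}(x)}|\nabla u|^2+C(u^2+u^q)(x).
\]
Hence $\int(\mathcal A_\sigma u)^2$, $\int(\mathcal B_\sigma u)^2$ and $\int(\mathcal B_\sigma u)^q$ are all at most $C$.

If $\eps/\sigma$ is small, we test \eqref{eq:sob} on $N$ with $\sfT u$. Theorem \ref{thm:T} gives
\[
\sfS_q(N)\le\sfS_q(M)+C\eps/\sigma .
\]
If $\eps/\sigma$ is not small, this inequality is trivial. Lemma \ref{lem:conc} and symmetry give \eqref{eq:sub}.

\smallskip
\noindent{\sc Step 2}. We show that, for small $\eta$,
\begin{equation}\label{eq:qcont}
|\sfS_q(M)-\sfS_{2^*}(M)|\le C\eta|\log\eta| .
\end{equation}
H\"older's inequality gives $\sfS_{2^*}\le(1+C\eta)\sfS_q$.

For the other direction let $q'\coloneqq q+\eta/2$. Then $1=\int u_{q'}^{q'}\le\|u_{q'}\|_{L^\infty}^{\eta/2}\int u_{q'}^q$. Testing with $u_{q'}$ and using Lemma \ref{lem:conc},
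\[
\log\sfS_q\le\log\sfS_{q'}+\frac\eta q\log\|u_{q'}\|_{L^\infty}\le\log\sfS_{q'}+C\eta|\log\eta| .
\]
We iterate this inequality along $2^*-2^{-i}\eta$. Testing with a fixed smooth function shows that $\limsup_{\tilde q\uparrow2^*}\sfS_{\tilde q}\le\sfS_{2^*}$. This proves \eqref{eq:qcont}.

\smallskip
\noindent{\sc Step 3}. We may assume that $\eps$ is small. By \eqref{eq:sub} and \eqref{eq:qcont},
\[
|\sfS_{2^*}(M)-\sfS_{2^*}(N)|\le C\big(\eps\eta^{-a}+\eta|\log\eta|\big).
\]
The choice $\eta=(\eps/|\log\eps|)^{1/(1+a)}$ gives \eqref{eq:crit}. The last assertion of the theorem is proved in Appendix \ref{app:ex}.
\end{proof}

\appendix

\section{Concentration of subcritical extremal functions}\label{app:conc}

The proof combines an Obata-type identity, in the form due to Gidas-Spruck and Bidaut-V\'eron-V\'eron (see \cite{BVV}, and also \cite[Section 5]{NV24}), with an iteration of Aida and Stroock \cite{AS}.

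\begin{proof}[Proof of Lemma \ref{lem:conc}]
We may assume $\sigma<1$. Set $w\coloneqq u^{-(q-2)/2}$ and $\nu\coloneqq2q/(q-2)>n$, so that $u^q=w^{-\nu}$ and $\min w=\sigma$. We write $[\phi]\coloneqq\int\phi\,u^q$. By \eqref{eq:harnack}, on the ball of radius $\sigma$ centred at a maximum point of $u$ we have $u\ge c\|u\|_{L^\infty}$ and $w\le C\sigma$. Hence
\begin{equation}\label{eq:core}
1=[1]\ge c\,\sigma^{n-\nu},\qquad[w^{-1}]\ge c\,\sigma^{n-\nu-1}\ge c/\sigma .
\end{equation}
If $\nu\ge n+\frac14$, the first inequality gives $\sigma\ge c$. So assume $\nu<n+\frac14$. Then $\nu-n$ is comparable to $\eta$.

\smallskip
\noindent{\sc Step 1}. Equation \eqref{eq:EL} becomes
\begin{equation}\label{eq:w}
w\Delta w=\tfrac\nu2|\nabla w|^2+s-bw^2,\qquad s\coloneqq\tfrac{q-2}2\,\sfS_q(M),\quad b\coloneqq\tfrac{q-2}2\Lambda,
\end{equation}
and $s,b\in[c,C]$. Multiplying by $w^{\gamma-\nu}$ and integrating, we get
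\begin{equation}\label{eq:mom}
\big(\tfrac\nu2-1-\gamma\big)[w^\gamma|\nabla w|^2]=s[w^\gamma]-b[w^{\gamma+2}],\qquad\forall\gamma\in\R .
\end{equation}
By H\"older's inequality, $[w^\gamma]=\int u^{q(1-\gamma/\nu)}\le C$ for $0\le\gamma\le\nu$.

Let $X\coloneqq\nabla^2w(\nabla w)-\frac1\nu\Delta w\,\nabla w$. Differentiating \eqref{eq:w} gives $w\nabla\Delta w=\nu X-2bw\nabla w$. Together with Bochner's formula this yields
\[
{\rm div}(w^{1-\nu}X)=w^{1-\nu}\Big(|\nabla^2w|^2-\tfrac1\nu(\Delta w)^2+\Ric(\nabla w,\nabla w)-2b\tfrac{\nu-1}\nu|\nabla w|^2\Big).
\]
We integrate and use $|\nabla^2w|^2\ge\frac1n(\Delta w)^2$, which gives $\eta[w(\Delta w)^2]\le C[w|\nabla w|^2]$. By \eqref{eq:w} we have $s/w\le\Delta w+bw$. Since $[w^3]\le C$, it follows that
\begin{equation}\label{eq:obata}
[w^{-1}]\le C+C\eta^{-1}[w|\nabla w|^2].
\end{equation}

\noindent{\sc Step 2}. If $n=3$, then \eqref{eq:mom} with $\gamma=1$ gives $[w|\nabla w|^2]\le C$. If $n=4$, the same bound follows from \eqref{eq:mom} with $\gamma=0$ and $\gamma=2$, since $w\le1+w^2$. In both cases \eqref{eq:core} and \eqref{eq:obata} give $\sigma\ge c\eta$.

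\smallskip
\noindent{\sc Step 3}. Let $n\ge5$. For $|\gamma|\le1$, \eqref{eq:mom} gives $[w^\gamma|\nabla w|^2]\le2s[w^\gamma]$. The second variation of the Sobolev quotient at $u$ in the direction $u\phi$ is non-negative, that is,
\[
2s\big([\phi^2]-[\phi]^2\big)\le[w^2|\nabla\phi|^2].
\]
Taking $\phi=w^{\gamma/2}$ we obtain $(1-\gamma^2/4)[w^\gamma]\le[w^{\gamma/2}]^2$. We iterate with $\gamma=\pm2^{-i}$, $i\ge0$. The product $\prod_{i\ge 0}(1-4^{-i-1})^{-2^i}$ converges, so $[w^{\pm1}]\le C\exp(\pm[\log w])$. Therefore
\[
[w|\nabla w|^2]\le C[w]\le C/[w^{-1}].
\]
Now \eqref{eq:obata} gives $[w^{-1}]\le C\eta^{-1/2}$, and \eqref{eq:core} gives $\sigma\ge c\eta^{1/2}$.
\end{proof}

\section{Optimality of the exponent \texorpdfstring{$2/3$}{2/3}}\label{app:ex}

We prove the last assertion of Theorem \ref{thm:sob}. The examples have non-negative curvature, so after rescaling we may assume $\Lambda=n(n-2)/4$. Put $\sfS\coloneqq\Lambda\,\vol(\mathbb S^n)^{2/n}$.

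Fix a smooth function $\zeta$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and a small constant $c_0>0$. For small $\sigma>0$, let $X_\sigma$ be the completion of $(0,\pi)\times\mathbb S^{n-1}$ for the metric
\[
\d t^2+\phi_\sigma(t)^2g_{\mathbb S^{n-1}},\qquad\phi_\sigma(t)\coloneqq\tfrac12\big(1-c_0\sigma^2\zeta(t/\sigma)\big)\sin t .
\]
Let $X_0$ correspond to $\phi_0\coloneqq\frac12\sin t$.

We have $|\phi_\sigma'|<1$ and $\phi_\sigma''/\phi_\sigma=-1+O(c_0)$. So $X_\sigma$ has positive sectional curvature away from its two tips, and $X_0$ has sectional curvature at least $1$. The two metrics agree outside $\{t\le\sigma\}$ and differ by a factor $1+O(\sigma^2)$ inside. A minimizing geodesic of either metric has length at most $2\sigma$ in that set. Hence
\[
\sfd_{GH}(X_\sigma,X_0)\le C\sigma^3 .
\]
Rounding off the tips in shrinking neighbourhoods gives smooth manifolds $M_i\to X_0$ with curvature at least $1$, and $N_i\to X_\sigma$ with positive curvature. All of them lie in one class $\cM(n,D,V)$.

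Let $\vartheta_\sigma\coloneqq\big(\frac12(1-c_0\sigma^2)\big)^{n-1}$. By \eqref{eq:ilias}, $\sfS_{2^*}(M_i)\to\vartheta_0^{2/n}\sfS$.

On $X_\sigma$, consider functions of $t$ with compact support in $(0,\sigma/2)$. Their Sobolev quotient is $\vartheta_\sigma^{2/n}$ times the quotient of the same function on $\mathbb S^n$. The infimum of the latter is $\sfS$, because bubbles can be concentrated at the pole and points have zero capacity. These functions can be used on $N_i$ for large $i$, so $\limsup_i\sfS_{2^*}(N_i)\le\vartheta_\sigma^{2/n}\sfS$.

For each small $\sigma$ and large $i$ we thus have
\[
\sfd_{GH}(M_i,N_i)\le C\sigma^3,\qquad\sfS_{2^*}(M_i)-\sfS_{2^*}(N_i)\ge c\,\sigma^2 ,
\]
which proves the assertion. \qed

\end{document}
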